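\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Independent Baik--Rains modes in a two species exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stationary Arndt--Heinzel--Rittenberg exclusion process at the rates for which product measures are invariant. We prove that the integrated currents of its two normal modes converge to independent Baik--Rains variables, and that their time correlations converge to the KPZ scaling function, as predicted by nonlinear fluctuating hydrodynamics. Neither species is Markov on its own, so the results for one species do not apply.
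\end{abstract}

\section{Introduction}
The Arndt--Heinzel--Rittenberg (AHR) model \cite{AHR} is an exclusion process on $\mathbb Z$ with two species of particles, $+$ and $-$, driven in opposite directions. With $0$ denoting a vacancy, neighbouring sites exchange their contents according to
\begin{equation}\label{eq:rates}
{+}\,0\to0\,{+}\ \text{ at rate }\beta,\qquad 0\,{-}\to{-}\,0\ \text{ at rate }\alpha,\qquad {+}\,{-}\to{-}\,{+}\ \text{ at rate }\alpha+\beta .
\end{equation}
In general the third rate is a free parameter. We always take it to be the sum of the other two, which makes all translation invariant product measures stationary \cite{Kar}.

For systems with \emph{one} conserved density, stationary fluctuations in the Kardar--Parisi--Zhang (KPZ) class are well understood. In the totally asymmetric exclusion process (TASEP) the integrated current along the characteristic has fluctuations of order $t^{1/3}$ with the Baik--Rains law \cite{BR,PS02,FS}, and the two-point function spreads on the scale $t^{2/3}$ with a universal profile $f_{\rm KPZ}$ \cite{PS04,BFP}. The Baik--Rains limit also holds for partial asymmetry \cite{Agg}.

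For systems with \emph{several} conserved densities the corresponding theory is nonlinear fluctuating hydrodynamics \cite{vB,Spohn}. It rests on a decoupling hypothesis: normal modes with distinct speeds and non-zero self-coupling should behave as independent KPZ systems. Each should therefore have the correlation profile $f_{\rm KPZ}$ and a Baik--Rains integrated current \cite{MS}. Ferrari, Sasamoto and Spohn \cite{FSS} chose the stationary AHR model as a test case and confirmed the predicted correlations by simulation.

Rigorous results have been of three kinds. Under weak asymmetry, stochastic Burgers equations have been derived for several multi-species models \cite{BFS,CGMO}. For the exclusion process with first and second class particles, where each mode is by itself a one species exclusion process, decoupling is studied in \cite{FG}. Closest to our work, Chen, de Gier, Hiki, Sasamoto and Usui \cite{CGHS,CGHSU} treated \eqref{eq:rates} by the Bethe ansatz (see also \cite{Can}). For finitely many particles in a step--Bernoulli initial state, they showed that the probability of total crossing tends to a product of a Tracy--Widom and a Gaussian distribution. In that limit only one mode has KPZ fluctuations. To our knowledge the stationary prediction has remained open, even at the level of the exponent $1/3$.

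Our method comes from the five vertex model. De Gier, Kenyon, Wheeler and Zhou \cite{GKWZ} recently computed its partition function on a rectangle in two steps. They diagonalise the transfer matrix by determinants with a row-dependent power and inhomogeneous spectral parameters, and they invert the eigenvalue relation by a contour integral orthogonality. We take the same two steps, with the spectral variables of each species serving as the inhomogeneities of the other.

Here we prove the stationary prediction for \eqref{eq:rates}, for all $\alpha,\beta>0$ and all positive densities, including the independence of the two modes: see Theorem~\ref{thm:main} and Corollary~\ref{cor:two}. Along the way we obtain an orthogonality relation for partially crossed configurations, a stochastic rule for removing particles from an eigenfunction, and an exact series that sees both modes at once.

\section{The model}
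Let $\omega_t(x)\in\{+,0,-\}$ be the letter at site $x$ at time $t$. Give the letters the velocities $v_+=\beta$, $v_0=0$, $v_-=-\alpha$, so that $\sigma\tau\to\tau\sigma$ at rate $\max(v_\sigma-v_\tau,0)$. Under $\Pb$ the initial letters are independent with probabilities $\rho_+,\rho_0,\rho_->0$. Put $\bar v=\sum_\sigma\rho_\sigma v_\sigma$.

The height vector $N=(N_+,N_0,N_-)$ is defined by $N(0,0)=0$, by $N_\sigma(x,t)-N_\sigma(x-1,t)=\mathbf 1[\omega_t(x)=\sigma]$, and by the rule that an exchange of the sites $x,x+1$ changes only $N(x,\cdot)$. Thus $-N_\sigma(0,t)$ is the integrated current of $\sigma$, and
\begin{equation}\label{eq:mean}
\Eb N_\sigma(x,t)=\rho_\sigma\big(x-(v_\sigma-\bar v)t\big).
\end{equation}
Let $U(\mu)=\sum_\sigma\rho_\sigma\log(\mu-v_\sigma)$. Its critical points $\theta_1=a\in(0,\beta)$ and $\theta_2=-b\in(-\alpha,0)$ parametrise the densities. Indeed, the residues of $U'(\mu)=(\mu-a)(\mu+b)/\big(\mu(\mu-\beta)(\mu+\alpha)\big)$ are
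\begin{equation}\label{eq:rho}
\rho_+=\frac{(\beta-a)(\beta+b)}{\beta(\alpha+\beta)},\qquad\rho_0=\frac{ab}{\alpha\beta},\qquad\rho_-=\frac{(\alpha+a)(\alpha-b)}{\alpha(\alpha+\beta)} .
\end{equation}
For $k=1,2$ define the speed, susceptibility and height of the $k$th normal mode by
\begin{equation}
\lambda_k=\theta_k-\bar v,\qquad\chi_k=\sum_\sigma\frac{\rho_\sigma}{(\theta_k-v_\sigma)^2},\qquad H_k(N)=\sum_\sigma\frac{N_\sigma}{\theta_k-v_\sigma}-t,
\end{equation}
and write $H_k(x,t)=H_k(N(x,t))$. This variable has mean zero. At fixed $t$ its increments in $x$ are independent and bounded, with variance $\chi_k$. The relevant scales are
\[
\eps_k=(\chi_kt)^{-1/3},\qquad\ell_k=2\chi_k^{-1/3}t^{2/3}.
\]

Let $\mathsf F_w$ be the Baik--Rains distribution function \cite{BR}. Its normalisation is fixed by the following theorem of Ferrari and Spohn \cite{FS} on the TASEP: if $\beta=1$, $\rho_+=\rho_0=\frac12$ and $\rho_-=0$, then
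\begin{equation}\label{eq:FS}
\lim_{t\to\infty}\Pb\Big(2(N_0-N_+)\big(\lfloor2^{1/3}wt^{2/3}\rfloor,t\big)-t\ge-s(4t)^{1/3}\Big)=\mathsf F_w(s).
\end{equation}
The law $\mathsf F_w=\mathsf F_{-w}$ is continuous, with mean zero and finite variance $\mathsf g(w)$, and $f_{\rm KPZ}=\mathsf g''/4$ \cite{BR,PS04}.

\begin{theorem}\label{thm:main}
Fix $w_1,w_2,s_1,s_2\in\mathbb R$ and let $x_k=\lfloor\lambda_kt+w_k\ell_k\rfloor$. Then
\begin{equation}
\lim_{t\to\infty}\Pb\big({-\eps_1}H_1(x_1,t)\le s_1,\ {-\eps_2}H_2(x_2,t)\le s_2\big)=\mathsf F_{w_1}(s_1)\,\mathsf F_{w_2}(s_2).
\end{equation}
\end{theorem}

The local modes $\phi_k(x,t)=\chi_k^{-1/2}/(\theta_k-v_{\omega_t(x)})$ are centred and, at fixed $t$, orthonormal. Their correlation matrix is $\Sigma_{kl}(x,t)=\Eb[\phi_k(x,t)\phi_l(0,0)]$.

\begin{corollary}\label{cor:two}
We have $\Sigma_{12}=\Sigma_{21}$, and for $k=1,2$ and $\psi\in C^1_c(\mathbb R)$, as $t\to\infty$,
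\begin{equation}
\sum_x\Sigma_{kk}(x,t)\,\psi\Big(\frac{x-\lambda_kt}{\ell_k}\Big)\to\int f_{\rm KPZ}(w)\psi(w)\,dw,\qquad\sum_x\Sigma_{12}(x,t)\,\psi\Big(\frac{x-\lambda_kt}{\ell_k}\Big)\to0 .
\end{equation}
\end{corollary}

Appendix~\ref{app} checks that these constants are the predicted ones. We derive an exact formula in Section~\ref{sec:exact}, prove the theorem in Section~\ref{sec:limit} and deduce the corollary in Section~\ref{sec:two}.

We often use the \emph{mirror} symmetry. It reflects the lattice and interchanges $+\leftrightarrow-$, $\alpha\leftrightarrow\beta$, $a\leftrightarrow b$ and the two modes. Contours are positively oriented, and every contour integral includes its factor $1/2\pi\ii$.

\subsection{The Burke property}
We first replace the stationary state by one in which the two species start apart. This extends the use of a slow leading particle for the TASEP \cite{PS02}.

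\begin{lemma}\label{lem:burke}
Let $\pi$ be a product measure with marginals $\pi_\sigma$, and let $v_*\ge v_\sigma$ whenever $\pi_\sigma>0$.
\begin{enumerate}
\item[(i)] Run the exchanges on the sites $1,2,\dots$ starting from $\pi$. At rate $v_*-v_{\omega(1)}$ delete the first letter and shift the others down. Then the deleted letters form independent Poisson processes of rates $\pi_\sigma(v_*-v_\sigma)$.
\item[(ii)] Run the exchanges on $\dots,-2,-1$, and append letters at the right end according to such Poisson processes. Then $\pi$ is stationary.
\end{enumerate}
\end{lemma}
\begin{proof}
Local functions $\varphi$ form a core, as usual for a process seen from a tagged particle \cite{Lig}. Let $\bar v_\pi=\sum\pi_\sigma v_\sigma$. The bond $(x,x+1)$ contributes $\int\varphi\,(v_{\omega(x+1)}-v_{\omega(x)})\,d\pi$ to the integral of the generator applied to $\varphi$, and these terms telescope.

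In (i), give each deleted $\sigma$ a weight $z_\sigma$ with $|z_\sigma|\le1$. The integral of the weighted generator is
\[
\int\varphi\Big[(\bar v_\pi-v_{\omega(1)})-(v_*-v_{\omega(1)})+\sum_\sigma z_\sigma\pi_\sigma(v_*-v_\sigma)\Big]d\pi=\sum_\sigma(z_\sigma-1)\pi_\sigma(v_*-v_\sigma)\int\varphi\,d\pi .
\]
So the numbers of deletions up to time $t$ are independent Poisson variables. They are also independent of the state at time $t$, which has law $\pi$. The Markov property gives (i). In (ii) the bracket is $(v_{\omega(-1)}-\bar v_\pi)+(v_*-v_{\omega(-1)})-(v_*-\bar v_\pi)=0$.
\end{proof}

Let $\Pb^+$ be $\Pb$ conditioned on $\omega_0(1)=+$, and let $\Pb^0$ be conditioned in addition on $\omega_0(0)=-$. Tag these particles. Starting from them, label the pluses $1,2,\dots$ towards the left and the minuses $1,2,\dots$ towards the right. By Lemma~\ref{lem:burke}, under $\Pb^+$ the letters to the left of the tagged plus are independent with law $\rho$ at every time.

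The \emph{leader process} also starts with a minus at $0$ and a plus at $1$, and is labelled in the same way. Independently, each site $x<0$ is vacant with probability $a/\beta$ and otherwise holds a plus. Each site $x>1$ is vacant with probability $b/\alpha$ and otherwise holds a minus. Put
\[
a_1=a,\quad a_i=\beta\ \ (i\ge2),\qquad b_1=b,\quad b_j=\alpha\ \ (j\ge2).
\]
Plus $i$ passes a vacancy at rate $a_i$, minus $j$ passes a vacancy at rate $b_j$, and they pass each other at rate $a_i+b_j$. Particles of the same sign never exchange.

\begin{proposition}\label{prop:couple}
The leader process and the process under $\Pb^0$ can be coupled so that at all times they have the same tagged particles, with the same letters and heights between them.
\end{proposition}
\begin{proof}
In both processes the two outer regions evolve autonomously and independently, and they feed letters into the inner region. By Lemma~\ref{lem:burke}(i), vacancies and minuses enter from the right as Poisson processes. The rates are $\beta\rho_0$ and $(\alpha+\beta)\rho_-$ under $\Pb^0$, and $ab/\alpha$ and $(a+\alpha)(1-b/\alpha)$ in the leader process. They agree by \eqref{eq:rho}. The left side is the mirror image, and the inner exchange rates are the same.
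\end{proof}

\section{An exact formula}\label{sec:exact}
This section concerns the leader process. Let $\xi_i$ be the value of $N_0$ at plus $i$, and let $\eta_j$ be the value of $-N_0$ at minus $j$. Let $Y$ be the set of $(i,j)$ such that plus $i$ is to the right of minus $j$. It is a finite Young diagram, with row lengths $c_i$ and column lengths $c'_j$. We have
\begin{equation}\label{eq:state}
\xi_1\ge\xi_2\ge\cdots,\qquad\eta_1\ge\eta_2\ge\cdots,\qquad\xi_i+\eta_j\ge0\ \text{ on }Y,\qquad\xi_i+\eta_j\le0\ \text{ off }Y .
\end{equation}

\subsection{Eigenfunctions and removal of particles}
Fix $I,J\ge1$ and variables $\mu_1,\dots,\mu_I,\nu_1,\dots,\nu_J$ of modulus greater than $\max(\alpha,\beta)$. Set $\mu_i=a_i$ for $i>I$ and $\nu_j=b_j$ for $j>J$. With $P_i(\mu)=\prod_{n\le i}(\mu-a_n)$ and $Q_j(\nu)=\prod_{n\le j}(\nu-b_n)$, let
\begin{equation}\label{eq:M}
M=\prod_{i=1}^I\frac{(\mu_i/a_i)^{\xi_i}}{P_i(\mu_i)}\prod_{j=1}^J\frac{(\nu_j/b_j)^{\eta_j}}{Q_j(\nu_j)}\prod_{(i,j)\in Y}\frac{\mu_i+\nu_j}{a_i+b_j}.
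\end{equation}
Let $F=F(\xi,\eta,Y)$ be the signed sum of $M$ over all permutations of $\mu_1,\dots,\mu_I$ and of $\nu_1,\dots,\nu_J$. Write $F_t$ for its value at time $t$.

\begin{remark}
For fixed $\nu$, the sum over the $\mu$'s is a determinant with rows $\mu^{\xi_i}P_i(\mu)^{-1}\prod_{j\le c_i}(\mu+\nu_j)$, up to constants. After a change of variable this has the form of the eigenfunctions of \cite{GKWZ}, with the $\nu_j$ among the inhomogeneities. The one species factors go back to \cite{Sch,RS}, and the scattering factor $\mu+\nu$ is that of \cite{CGHS,CGHSU}.
\end{remark}

We shall use the following \emph{blocking relation}. Suppose $2\le i\le I$, $\xi_i=\xi_{i-1}$, and $\mu_{i-1},\mu_i$ are paired with the same $\nu_j$'s in $M$. Then $(\mu_i-a_i)M$ is symmetric in $\mu_{i-1},\mu_i$, so its signed sum vanishes.

\begin{proposition}\label{prop:eigen}
With $\Lambda=\sum_{i\le I}(\mu_i-a_i)$ and $\hat\Lambda=\sum_{j\le J}(\nu_j-b_j)$, we have $\Eb F_t=e^{t(\Lambda+\hat\Lambda)}\,\Eb F_0$.
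\end{proposition}
\begin{proof}
Apply the generator to $M$. Plus $i$ with a vacancy on its right contributes $(\mu_i-a_i)M$, and minus $j$ with a vacancy on its left contributes $(\nu_j-b_j)M$. An adjacent pair ${+}{-}$ contributes the sum of these two expressions. The terms missing from $(\Lambda+\hat\Lambda)M$ belong to particles blocked by their own species, and their signed sums vanish by the blocking relation. So $F$ is an eigenfunction.

The jumps that change $M$ have bounded total rate and multiply it by bounded factors. Initially $M$ is bounded, since $\xi_i,\eta_j\le0$. This justifies taking expectations, locally uniformly in the variables.
\end{proof}

A \emph{sweep} of the pluses $1,\dots,n$ is the following random update. For $i=1,\dots,n$ in this order, increase $\xi_i$ by one with probability $a_i/(a_i+\alpha)$, unless it would then exceed the updated $\xi_{i-1}$. This is one step of the Bernoulli TASEP with blocking, see \cite{DW}.

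For each $j>J$, in decreasing order of $j$, sweep the pluses $1,\dots,c'_j$, and call the result $\xi^\sharp$. Define $\eta^\sharp$ by the mirror rule with independent randomness, and let $Y^\sharp=Y\cap([I]\times[J])$, where $[I]=\{1,\dots,I\}$.

\begin{lemma}\label{lem:remove}
The state $(\xi^\sharp,\eta^\sharp,Y^\sharp)$ satisfies \eqref{eq:state} on $[I]\times[J]$, and $F(\xi,\eta,Y)$ is the average of $F(\xi^\sharp,\eta^\sharp,Y^\sharp)$ over the sweeps.
\end{lemma}
\begin{proof}
Let $j>J$ be the last column of $Y$. Its cell in row $i\le I$ contributes
\[
\frac{\mu_i+\alpha}{a_i+\alpha}=\frac{a_i}{a_i+\alpha}\cdot\frac{\mu_i}{a_i}+\frac{\alpha}{a_i+\alpha},
\]
which is a random increase of $\xi_i$. Expand these factors for $i=1,2,\dots$ in turn. At step $i$ the rows $i-1$ and $i$ have the same remaining cells. So if $\xi_i=\xi_{i-1}$, the blocking relation lets us replace $\mu_i/a_i$ by $1$. This is a sweep. Repeat for the other columns $j>J$, and then for the rows $i>I$.

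Sweeps preserve the ordering and only increase coordinates. If $(i,j)\in[I]\times[J]$ is not in $Y$, then neither $\xi_i$ nor $\eta_j$ is ever swept. Hence \eqref{eq:state} persists.
\end{proof}

\subsection{Explicit expression for $\Eb F_0$}
From now on a hat denotes the mirror image. Put $\Pi=\prod_{i\le I}a_i/\mu_i$ and
\[
\mathcal A=\Big(1-\frac a\beta\Big)^{I-1}\prod_{i<i'\le I}(\mu_i-\mu_{i'})\prod_{i=1}^I\frac{\mu_i}{(\mu_i-a)P_I(\mu_i)} .
\]
\begin{proposition}\label{prop:init}
We have $\Eb F_0=\mathcal A\hat{\mathcal A}\,\Theta/(a+b)$, where $\Theta=\Lambda(1-\hat\Pi)+\hat\Lambda(1-\Pi)$.
\end{proposition}
\begin{proof}
Write $f_1\wedge\dots\wedge f_d$ for the determinant with rows $f_i(\mu)$, and let $r=a/\beta$. Initially $\xi_1=0$, and the gaps $\xi_{i-1}-\xi_i$ are independent and geometric with ratio $r$, that is, equal to $n\ge0$ with probability $(1-r)r^n$. We claim that for $k\ge2$
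\begin{equation}\label{eq:wedge}
E_k(n):=\Eb\Big[\bigwedge_{i=k}^I\frac{(\mu/\beta)^{\xi_i}}{P_i}\ \Big|\ \xi_{k-1}=n\Big]=(1-r)^{I-k+1}\bigwedge_{i=k}^I\frac{\mu\,(\mu/\beta)^n}{(\mu-a)P_i}.
\end{equation}Both sides depend on $n$ through the same exponential factor. It therefore suffices that the right side satisfies the recursion $E_k(n)-rE_k(n-1)=(1-r)(\mu/\beta)^nP_k^{-1}\wedge E_{k+1}(n)$. Remove the common factor $(\mu/\beta)^n/((\mu-a)P_I)$ from all rows. With $d=I-k+1$ the recursion becomes
\begin{equation}\label{eq:wedge2}
\mu^d\wedge\dots\wedge\mu-a\beta^{d-1}\,\mu^{d-1}\wedge\dots\wedge1=(\mu-a)(\mu-\beta)^{d-1}\wedge\mu^{d-1}\wedge\dots\wedge\mu .
\end{equation}
This holds because only the leading and constant terms of the first row on the right contribute.

Now adjoin the first row. By \eqref{eq:wedge2} with $d=I$ we have $P_1^{-1}\wedge E_2(0)=\mathcal A(1-\Pi)$. Modulo $\mu,\dots,\mu^{I-1}$ the polynomial $\mu P_I$ equals $\mu^{I+1}-\mu^I\sum_{i\le I}a_i$, so $\mu P_1^{-1}\wedge E_2(0)=\mathcal A\Lambda$. Since initially $Y=\{(1,1)\}$, these two identities and their mirror images give the result.
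\end{proof}

\subsection{Orthogonality}
We observe the configuration at two \emph{corners} $(I_k,J_k,K_k)$, one for each mode. Assume
\[
1\le I_1<I_2=I,\qquad1\le J_2<J_1=J,\qquad K_2<0<K_1 .
\]
The mirror symmetry interchanges $(I_1,J_1,K_1)$ and $(J_2,I_2,-K_2)$. Let $D=([I_1]\times[J_1])\cup([I_2]\times[J_2])$, with row lengths $d_i$ and column lengths $d'_j$.

Call the indices $i\le I_1$ and $j\le J_2$, and their variables, \emph{leading}. Call the others \emph{trailing}. Put $\bar\xi_i=K_1$ and $\bar\eta_j=-K_2$ for leading indices, and $\bar\xi_i=K_2$ and $\bar\eta_j=-K_1$ for trailing ones. Then $\bar\xi_i+\bar\eta_j\ge0$ on $D$. Define
\begin{equation}\label{eq:dual}
\widetilde F=\prod_{i=1}^I\frac{P_{i-1}(\mu_i)}{(\mu_i/a_i)^{\bar\xi_i}}\prod_{j=1}^J\frac{Q_{j-1}(\nu_j)}{(\nu_j/b_j)^{\bar\eta_j}}\prod_{(i,j)\in D}\frac{a_i+b_j}{\mu_i+\nu_j},\qquad\langle F\rangle=\oint F\widetilde F\,d\mu\,d\nu .
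\end{equation}
The contours are circles about $0$ with distinct radii greater than $\max(\alpha,\beta)$.

\begin{theorem}[Orthogonality]\label{thm:orth}
Let $Y\subset[I]\times[J]$ and suppose that \eqref{eq:state} holds on $[I]\times[J]$. Then $\langle F\rangle$ does not depend on the radii and lies in $[0,1]$. It vanishes unless
\begin{equation}\label{eq:cond}
D\subset Y,\qquad\xi_{I_1}\ge K_1,\qquad\eta_{J_2}\ge-K_2 .
\end{equation}
It equals $1$ if in addition $\xi_{I_2}\ge K_2$ and $\eta_{J_1}\ge-K_1$.
\end{theorem}
\begin{proof}
In a term of the signed sum $F$, say that $\mu_i$ is \emph{in row} $r$ if it replaces $\mu_r$ in \eqref{eq:M}. Say likewise that $\nu_j$ is in column $s$.

\emph{Independence of the radii.} Interchanging two circles produces the residue at $\mu_i=-\nu_j$ for some $(i,j)\in D$. Regard it as a function of $\nu_j$. Its apparent poles at $\nu_j=-\mu_{i'}$ and $\nu_j=\nu_{j'}$ are cancelled by the antisymmetry of $F$, so it is analytic outside the circle.

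A term with $\mu_i$ in row $r$ and $\nu_j$ in column $s$ has no residue if $(r,s)\in Y$. Otherwise $c_r<s$ and $c'_s<r$, and the degree of its residue at infinity is
\[
(\xi_r+\eta_s)+(c_r-s)+(c'_s-r)-(\bar\xi_i+\bar\eta_j)+(j-d_i)+(i-d'_j)\le-2 .
\]
Hence the residue integrates to zero.

\emph{Vanishing.} Put all $\mu$ circles outside all $\nu$ circles, and fix $k$. In each term some $\mu_i$ with $i\le I_k$ is in a row $r\ge I_k$. The degree of the integrand in this variable is
\[
\xi_r+c_r-r+i-1-\bar\xi_i-d_i\le(\xi_{I_k}+c_{I_k})-(K_k+J_k)-1 .
\]
Thus $\langle F\rangle\ne0$ implies $\xi_{I_k}+c_{I_k}\ge K_k+J_k$, and by symmetry $\eta_{J_k}+c'_{J_k}\ge-K_k+I_k$. If $(I_k,J_k)\notin Y$, the sum of these inequalities contradicts \eqref{eq:state}. So $D\subset Y$. Then $c_{I_1}=J_1$ and $c'_{J_2}=I_2$, and \eqref{eq:cond} follows.

\emph{Evaluation.} Assume \eqref{eq:cond} and put the trailing circles innermost. If a trailing variable is in a leading row or column, the term is analytic inside that variable's circle and contributes zero. In all other terms the denominators $\mu_i+\nu_j$ of $\widetilde F$ cancel against $M$.

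Let $n\ge I_1$ be maximal with $\xi_n\ge K_2$. The variable $\mu_i$ in row $1$ has no pole unless $i=1$. In that case the integral sets $\mu_1=a_1$, with factor $1$. Continuing row by row, we set $\mu_r=a_r$ for all $r\le n$. In the same way we set $\nu_s=b_s$ whenever $\eta_s\ge-K_1$. If no variables remain, the result is $1$.

Any remaining row $r$ and column $s$ have $\xi_r+\eta_s<K_2-K_1<0$, so $(r,s)\notin Y$. The integral therefore factorises into two one species integrals. In the $\mu$ integral, row $r$ carries the factor $((\mu+\alpha)/(\alpha+\beta))^{c_r-J_2}$. Remove these factors by sweeps of the remaining rows, as in Lemma~\ref{lem:remove}. We get a convex combination of one species integrals without cross factors. By the degree and residue arguments just given, each is the indicator that its last coordinate is at least $K_2$. So the $\mu$ integral lies in $[0,1]$, and so does its mirror image.
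\end{proof}

Combining Theorem~\ref{thm:orth} with Lemma~\ref{lem:remove} and Propositions~\ref{prop:eigen} and \ref{prop:init} gives our exact formula.

\begin{proposition}\label{prop:exact}
Let $Z=\big\langle e^{t(\Lambda+\hat\Lambda)}\mathcal A\hat{\mathcal A}\,\Theta\big\rangle/(a+b)$. Let $\mathcal G$ be the event that $D\subset Y$, $\xi_{I_2}\ge K_2$ and $\eta_{J_1}\ge-K_1$ at time $t$. Then $Z=\Eb\langle F_t\rangle$, and
\begin{equation}\label{eq:exact}
\big|Z-\Pb\big(\xi^\sharp_{I_1}\ge K_1,\ \eta^\sharp_{J_2}\ge-K_2\big)\big|\le\Pb(\mathcal G^c),
\end{equation}
where the probabilities refer to the leader process at time $t$ and to the sweeps.
\end{proposition}

\section{Scaling limit}\label{sec:limit}
We place the corners slightly away from the mean height, so that $\mathcal G$ is likely but few sweeps are relevant. Let $L=t^{3/5}$. Define the corners by rounding the right sides of
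\begin{equation}\label{eq:corners}
\begin{aligned}
N^{(1)}:=(1-I_1,K_1,J_1-1)&=\Eb N(x_1,t)+\Big(L,\ \frac{aL}{\beta-a}-\frac{as_1}{\eps_1},\ 0\Big),\\
N^{(2)}:=(1-I_2,K_2,J_2-1)&=\Eb N(x_2,t)-\Big(0,\ \frac{bL}{\alpha-b}-\frac{bs_2}{\eps_2},\ L\Big).
\end{aligned}
\end{equation}
By \eqref{eq:mean} we have $N^{(k)}_\sigma=t\rho_\sigma(\theta_k-v_\sigma)+O(t^{2/3})$, so the corners are admissible for large $t$. Moreover
\begin{equation}\label{eq:Hcorner}
H_k(N^{(k)})=-s_k/\eps_k+O(1),\qquad H_1(N^{(2)})\le-cL,\qquad H_2(N^{(1)})\le-cL .
\end{equation}
Here and below $c$ and $\mathsf c$ denote small and large positive constants independent of $t$.

\subsection{Contours}
In the upper half plane let $S_k(\mu)=\mu-\sum_\sigma\rho_\sigma(\theta_k-v_\sigma)\log(\mu-v_\sigma)$. Then
\begin{equation}\label{eq:S}
S_k'(\mu)=(\mu-\theta_k)U'(\mu),\qquad S_2-S_1=(a+b)U,
\end{equation}
and $S_k(\mu)-S_k(\theta_k)\sim-\chi_k(\mu-\theta_k)^3/3$ near $\theta_k$. Let $A_k$ be the steepest ascent curve of $\Re S_k$ leaving $\theta_k$ at angle $\pi/3$. Let $B_k$ be the steepest descent curve leaving at angle $2\pi/3$.

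\begin{lemma}\label{lem:curves}
The curves $A_k$ and $B_k$ stay in $\Re\mu>\theta_k$ and $\Re\mu<\theta_k$ respectively, and go to infinity with bounded positive imaginary part. Along all four curves $\Re U$ is strictly increasing. The curve $A_2$ does not meet $A_1$, and it meets $B_1$ exactly once, transversally.
\end{lemma}
\begin{proof}
We have $\Re S_k'(\theta_k+\ii y)=\sum_\sigma\rho_\sigma y^2/(y^2+(\theta_k-v_\sigma)^2)>0$, so neither curve can return to the line $\Re\mu=\theta_k$.

A curve can end on the real axis only at a singularity or a critical point. Take $k=1$, the other case being its mirror image. The function $\Re S_1$ is $-\infty$ at $\beta$ and $+\infty$ at $0$ and $-\alpha$, and $\Im S_1(-b)=\Im S_1(a)-\pi\rho_0a$. This rules out all such endpoints. The imaginary part is bounded because $\Im S_k$ is constant on the curves.

By \eqref{eq:S}, $dU=dS_k/(\mu-\theta_k)$. Hence $\Re dU>0$ on all four curves, while $\Im dU<0$ on $A_k$ and $\Im dU>0$ on $B_k$. So $\Im S_2$ decreases along $A_1$ from the value $\Im S_2(a)=\Im S_2(-b)-\pi\rho_0b$, and $A_1$ stays a positive distance below $A_2$. Along $B_1$ the function $\Im S_2$ has positive derivative, which allows at most one crossing with $A_2$ and makes it transversal. There is a crossing because $A_2$ separates $a$ from $-\infty$.
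\end{proof}

Fix a large $R_0$. Stop $A_1$ when it reaches $\Re\mu=R_0$, add its complex conjugate, and close by a vertical segment. This gives a loop $\gamma$ around $\beta$. In the same way $B_1$, stopped at $\Re\mu=-2R_0$, gives a loop $\Gamma$ around $0$, $-b$ and $-\alpha$. We have
\begin{equation}\label{eq:cubic}
\Re\big(S_1(\mu)-S_1(a)\big)\ge c|\mu-a|^3\ \text{ on }\gamma,\qquad\Re\big(S_1(\mu)-S_1(a)\big)\le-c|\mu-a|^3\ \text{ on }\Gamma .
\end{equation}
Indent both loops so that they pass to the left of $a$, on arcs about $a$ of radius $\eps_1$ for $\gamma$ and $2\eps_1$ for $\Gamma$.

We also need a loop $\gamma_0$ around $\beta$ inside $\gamma$. It passes to the right of $a$ on an arc of radius $t^{-1/2}$, follows the rays $\arg(u-a)=\pm3\pi/10$ for a small fixed distance, and then runs close to $\gamma$. By Lemma~\ref{lem:curves} and $U''(a)<0$, it can be chosen so that for $u\in\gamma_0$
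\begin{equation}\label{eq:gamma0}
\begin{gathered}
\Re\big(U(u)-U(a)\big)\ge c|u-a|^2-\mathsf c/t,\\
\Re(u-a)\ge c|u-a|,\qquad\operatorname{dist}(u,\gamma)\ge c(|u-a|+\eps_1).
\end{gathered}
\end{equation}
The mirror contours $\hat\gamma,\hat\Gamma,\hat\gamma_0$ lie in the $\nu$ plane. The loop $-\hat\Gamma$ is built from $A_2$, so it surrounds $\gamma$ and crosses $\Gamma$ at two conjugate points.

\subsection{A series for $Z$}
The next lemma is a particle--hole expansion of the kind used for the periodic TASEP in \cite{BL}. For $p=(p_1,\dots,p_m)$ and $h=(h_0,\dots,h_m)$ put
\[
C(p,h)=\frac{\Delta(p)\Delta(h)}{\prod_{i,j}(p_i-h_j)},
\]
where $\Delta$ is the Vandermonde determinant. Up to sign, $C$ is the determinant of the matrix $1/(p_i-h_j)$ bordered by a row of ones.

\begin{lemma}\label{lem:ph}
Let $R$ be a monic polynomial of degree $n+1$ with all zeros inside a loop $\gamma$. Let $g$ be analytic and non-zero on and inside $\gamma$, and continuous on a contour $\Gamma$ outside $\gamma$. Then
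\begin{multline*}
\frac1{n!}\oint_{(\gamma+\Gamma)^n}\prod_{i\ne j}(\mu_i-\mu_j)\prod_i\frac{g(\mu_i)}{R(\mu_i)}\,d\mu\\
=(-1)^n\prod_{R(z)=0}g(z)\sum_{m=0}^n\frac1{m!\,(m+1)!}\oint_{\Gamma^m}dp\oint_{\gamma^{m+1}}dh\ C(p,h)^2\,\frac{\prod_i(gR)(p_i)}{\prod_j(gR)(h_j)} .
\end{multline*}
\end{lemma}
\begin{proof}
By continuity we may assume that the zeros are simple. Keep $m$ variables $p$ on $\Gamma$ and evaluate the others by residues. They occupy a set $z$ of $n-m$ distinct zeros, whose complement we call $h$. Factorising $R'$ gives
\[
\frac{\Delta(z)^2}{\prod R'(z_i)}=(-1)^{\binom{n+1}2}\frac{\Delta(h)^2}{\prod R'(h_j)},\qquad\frac{\prod_i(p-z_i)^2}{R(p)}=\frac{R(p)}{\prod_j(p-h_j)^2}.
\]
The sum over $h$ is then the residue expansion of the stated integral.
\end{proof}

Define
\[
G(\mu)=\frac{\mu\,e^{t\mu}}{(\mu+b)^2}\prod_\sigma(\mu-v_\sigma)^{-N^{(1)}_\sigma},\qquad V(u)=\prod_\sigma(u-v_\sigma)^{N^{(2)}_\sigma-N^{(1)}_\sigma},
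\]
\[
W(\mu)=(\mu-u)(\mu-a)\frac{G(\mu)}{G(a)},\qquad X=\frac{\prod(p_i+\hat h_j)\prod(h_i+\hat p_j)}{\prod(p_i+\hat p_j)\prod(h_i+\hat h_j)} .
\]
\begin{proposition}\label{prop:series}
We have
\begin{equation}\label{eq:series}
Z=\oint\frac{V(u)\,du}{V(a)(u-a)}\oint\frac{\hat V(\hat u)\,d\hat u}{\hat V(b)(\hat u-b)}\ \frac{(a+b)(u+\hat u)}{(u+b)(\hat u+a)}\sum_{m=0}^{I_1}\sum_{\hat m=0}^{J_2}\frac{T_{m,\hat m}(u,\hat u)}{m!\,(m+1)!\,\hat m!\,(\hat m+1)!},
\end{equation}
where
\[
T_{m,\hat m}=ab\oint\Theta\,X\,C(p,h)^2C(\hat p,\hat h)^2\,\frac{\prod W(p_i)\prod\hat W(\hat p_i)}{\prod W(h_j)\prod\hat W(\hat h_j)}\,dp\,dh\,d\hat p\,d\hat h .
\]
In $\Theta$ we now put $\Lambda=a+\sum p_i-\sum h_j$ and $\Pi=\prod h_j/(a\prod p_i)$, and likewise for $\hat\Lambda,\hat\Pi$. The variable $u$ runs over $\gamma_0$ and a small circle about $a$. The $h_j$ run over $\gamma$, the $p_i$ over $\Gamma$, and the hatted variables over the mirror contours. In addition, each $p_i$ runs over small circles about those points $-\hat p_j$ that lie outside $\Gamma$.
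\end{proposition}
\begin{proof}
The factors $\Pi$ and $\Lambda$ in $\Theta$ arise from multiplicative weights: divide each weight by $\mu$, or multiply it by $e^{\tau\mu}$ and differentiate at $\tau=0$. They can therefore be carried through Lemma~\ref{lem:ph}.

Antisymmetrise $\prod P_{i-1}(\mu_i)$ in \eqref{eq:dual} within the leading and the trailing variables. Each group acquires a second Vandermonde factor, and each trailing variable acquires a factor $P_{I_1}$. Keep the trailing circles innermost. Since $K_2<0$, Lemma~\ref{lem:ph} applies to the trailing $\mu$'s with empty $\Gamma$ and
\[
R=(\mu-a)(\mu-\beta)^{I_2-I_1},\qquad g=e^{t\mu}\mu^{1-K_2}\,\frac{\prod_{i\le I_1}(\mu_i-\mu)}{\prod_{j\le J_2}(\mu+\nu_j)} .
\]
Only $m=0$ occurs, and we call its variable $u$. Do the same for the trailing $\nu$'s, which do not interact with the trailing $\mu$'s. What remains is $\Theta/(a+b)$, the Vandermonde and cross factors of the leading variables, the expression
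\begin{multline*}
\Big(1-\frac a\beta\Big)^{I_1-1}\frac{e^{t(a-u)}}{u-a}\Big(\frac au\Big)^{1-K_2}\Big(\frac{a-\beta}{u-\beta}\Big)^{I_2-I_1}\\
\times\prod_{i\le I_1}e^{t(\mu_i-a_i)}\Big(\frac{a_i}{\mu_i}\Big)^{K_1}\Big(\frac{a_i+\alpha}{\mu_i+\alpha}\Big)^{J_1-J_2}\frac{\mu_i\,(\mu_i+\hat u)}{(\mu_i+b)(\mu_i-u)P_{I_1}(\mu_i)},
\end{multline*}
and its mirror image.

With the leading $\mu$'s on very large circles, deform the leading $\nu$ circles to $\hat\gamma+\hat\Gamma$ and apply the lemma with $R=(\nu-\hat u)Q_{J_2}$. The poles in $\mu_i$ are now $u,a,\beta$ inside $\gamma$, the points $0,-b,-\alpha$ inside $\Gamma$, and the points $-\hat p_j$, which lie outside $\gamma$. Apply the lemma once more, with $R=(\mu-u)P_{I_1}$.

The effect is to replace the leading $\mu$'s by $a_1,\dots,a_{I_1},u,p$ with $h$ removed, and similarly for the $\nu$'s. The factors free of $p,h,\hat p,\hat h$ multiply to
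\[
\frac1{a+b}\cdot\frac{u+\hat u}{(u+b)(\hat u+a)}\cdot\frac{a(a+b)G(a)V(u)}{(u-a)V(a)}\cdot\frac{b(a+b)\hat G(b)\hat V(\hat u)}{(\hat u-b)\hat V(b)} .
\]
Each $p_i$ carries the weight $G(a)W$, each $h_j$ carries its reciprocal, and the remaining cross factors form $X$.
\end{proof}

\subsection{Limit of the series}
\begin{proposition}\label{prop:limit}
With the corners \eqref{eq:corners}, $Z\to\mathsf F_{w_1}(s_1)\mathsf F_{w_2}(s_2)$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Write each $p_i,h_j$ as $a+\eps_1\zeta$ and each $\hat p_i,\hat h_j$ as $b+\eps_2\zeta$. Put $\eps=t^{-1/3}$. Away from the singularities $\log G=tS_1+O(t^{2/3})$. By \eqref{eq:corners} and \eqref{eq:Hcorner},
\[
(\log G)'(a)=s_1/\eps_1+O(1),\qquad(\log G)''(a)=2w_1/\eps_1^2+O(L).
\]
Hence, locally uniformly in $\zeta$,
\[
G(a+\eps_1\zeta)/G(a)\to e^{\varphi(\zeta)},\qquad\varphi(\zeta)=-\zeta^3/3+w_1\zeta^2+s_1\zeta .
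\]
Also $\log|G(\mu)/G(a)|$ differs from $t\Re(S_1(\mu)-S_1(a))$ by $O(|\zeta|+|\zeta|^2)$ on the contours. By \eqref{eq:cubic}, both $|G(p)/G(a)|$ on $\Gamma$ and $|G(a)/G(h)|$ on $\gamma$ are therefore at most $\mathsf c\,e^{-c|\zeta|^3}$.

\emph{A summable bound.} Let $u\in\gamma_0\cup\{a\}$ and $\hat u\in\hat\gamma_0\cup\{b\}$. In the following list we omit a factor $\mathsf c(1+|\zeta|)^{\mathsf c}$ per variable, which the cubic decay absorbs.
\begin{itemize}
\item By \eqref{eq:gamma0} and $|p-u|\le(|u-a|+\eps_1)(1+|\zeta|)$, the polynomial factors of $\prod W(p_i)/\prod W(h_j)$ contribute $\eps^{-2}$.
\item The differentials $dp\,dh$ contribute $\eps^{2m+1}$.
\item One factor $C(p,h)$ contributes $\eps^{-m}(m+1)^{(m+1)/2}$, by Hadamard's inequality.
\end{itemize}
The hatted variables obey the same bounds, and $\Theta$ contributes $\eps^2$. So far the power of $\eps$ is $m+\hat m$.

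What is left is $X\,C(p,h)C(\hat p,\hat h)$. Up to sign this is a single Cauchy determinant $\det[1/(x-y)]$, with $x$ running over $(p,-\hat h)$ and $y$ over $(h,-\hat p)$. Expand it into $(m+\hat m+1)!$ terms. Each term has at most $m+\hat m$ entries $1/(p-h)$ or $1/(\hat p-\hat h)$, and these are $O(1/\eps)$. The entries $1/(h+\hat h)$ are bounded.

Each entry $1/(p+\hat p)$ involves its own pair of variables. On $\Gamma\times\hat\Gamma$ it is singular only at the two transversal crossings. There it is integrable, and the weights are $O(e^{-ct})$. It also has a residue at $p=-\hat p$, on the arc of $-\hat\Gamma$ outside $\Gamma$. This arc is at a positive distance from $\gamma$, and on it
\[
\Big|\frac{G(p)\hat G(-p)}{G(a)\hat G(b)}\Big|=\exp\Big(t\Re\big[S_1(p)-S_1(a)-S_2(p)+S_2(-b)\big]+O(t^{2/3})\Big).
\]
The real part of the bracket is negative at the crossing. By \eqref{eq:S} it equals a constant minus $(a+b)\Re U(p)$. It thus decreases along $A_2$, and it is negative on the closing segment when $R_0$ is large. So each such residue gains a factor $e^{-ct}$, at the cost of a fixed power of $t$. Altogether
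\[
|T_{m,\hat m}|\le\mathsf c^{\,m+\hat m+1}(m+\hat m+1)!\,(m+1)^{(m+1)/2}(\hat m+1)^{(\hat m+1)/2},
\]
which is summable against the factorials in \eqref{eq:series}.

\emph{The outer integrals.} We have $\log V=-t(a+b)U+O(t^{2/3})$ and $(\log V)'(a)=H_1(N^{(2)})-H_1(N^{(1)})\le-cL$. By \eqref{eq:gamma0}, on $\gamma_0$
\[
|V(u)/V(a)|\le\mathsf c\,e^{-cL|u-a|}\le\mathsf c\,e^{-ct^{1/10}} .
\]
So only the residues at $u=a$ and $\hat u=b$ survive in the limit.

\emph{Factorisation.} For bounded $\zeta$'s we have $X\to1/(a+b)$ and $1-\Pi=\Lambda/a+O(\eps^2)$. Hence $ab\,\Theta X=\Lambda\hat\Lambda+o(\eps^2)$. The bounds above now give $Z\to\Phi(w_1,s_1)\Phi(-w_2,s_2)$, where
\[
\Phi(w_1,s_1)=\sum_{m\ge0}\frac1{m!\,(m+1)!}\int\Big(\sum h_j-\sum p_i\Big)C(p,h)^2\,\frac{\prod p_i^2e^{\varphi(p_i)}}{\prod h_j^2e^{\varphi(h_j)}}\,dp\,dh .
\]
The contours are the limits of $(\Gamma-a)/\eps_1$ and $(\gamma-a)/\eps_1$. The function $\Phi$ does not depend on the rates or densities.

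\emph{Identification of $\Phi$.} Repeat the computation without minuses, taking $\beta=1$ and $a=\frac12$. By Lemma~\ref{lem:burke}(i) the leader process is then the TASEP of \eqref{eq:FS} under $\Pb^+$, restricted to the tagged particle and those behind it. Use $I$ variables and a single threshold $K$. Then $\langle F\rangle=\mathbf 1[\xi_I\ge K]$ and $\Eb F_0=\mathcal A(1-\Pi)$.

Lemma~\ref{lem:ph} with $R=(\mu-a)P_I$ now expresses $\Pb^+(\xi_I\ge K)$ as the unhatted series at $u=a$. In it $ab\,\Theta X$ is replaced by $-a(1-\Pi)$, and $G=e^{t\mu}\mu^{1-K}(\mu-1)^{I-1}$. The event $\xi_I\ge K$ is $N_0(x,t)\ge K$ at $x=K+1-I$. Choose $I,K$ so that it is the event in \eqref{eq:FS}. The same estimates show that its probability tends to $\Phi(w,s)$. The conditioning at time zero does not affect the limit, by Lemma~\ref{lem:palm} below. Thus $\Phi(w,s)=\mathsf F_w(s)$.
\end{proof}

\begin{lemma}\label{lem:palm}
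Let $\Psi$ be a fixed bounded Lipschitz function of the variables $\eps_kH_k(x_k,t)$. Conditioning on an event of positive probability that involves finitely many initial letters changes $\Eb\Psi$ by $o(1)$.
\end{lemma}
\begin{proof}
Let $e$ be the indicator of the event divided by its probability. Let $e_y,\Psi_y$ be the translates of $e,\Psi$ by $y$. The conditional expectation equals $\Eb[n^{-1}\sum_{y=1}^ne_y\Psi_y]$ for every $n$. Since $H_k$ has bounded increments in space, $\Psi_y-\Psi=O(y\,t^{-1/3})$. Let $t\to\infty$ and then $n\to\infty$, using that $n^{-1}\sum e_y\to1$ in $L^1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It remains to show that the swept coordinates in \eqref{eq:exact} measure the normal modes. Under $\Pb^+$, read the letters at time $t$ leftwards from the tagged plus. Whenever a minus is read, sweep all the pluses read so far. The next lemma rests on the discrete Burke theorem \cite{HB}.

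\begin{lemma}\label{lem:gaps}
At the moment when plus $n$ is read, the current gaps $\xi_{i-1}-\xi_i$, $2\le i\le n$, are independent and geometric with ratio $r=a/\beta$.
\end{lemma}
\begin{proof}
Put $q=a/(a+\alpha)$ and $q'=\beta/(\alpha+\beta)$, so that $q'(r(1-q)+q)=q$. Suppose that a gap is geometric with ratio $r$, and that the particle in front of it jumps independently with probability $q$. The particle behind jumps and leaves the gap $d$ with probability
\[
q'(1-r)r^d\big(r(1-q)+q\big)=q(1-r)r^d .
\]
It stays and leaves the gap $d$ with probability $(1-q)(1-r)r^d$. For $d=0$ this is immediate, and for $d\ge1$ it follows from $(1-q')q/q'=r(1-q)$. Applying this along the line, a sweep preserves the law of the gaps. It moves the last particle with probability $q$, independently of the new gaps.

Now use induction on $n$, recalling that the letters are independent. While we wait for the next plus, its gap grows by one at each vacancy, and with probability $q$ at each minus. This gap is therefore independent of the others and geometric, with mean $(\rho_0+q\rho_-)/\rho_+$. The equation $U'(a)=0$ says that this mean is $a/(\beta-a)=r/(1-r)$.
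\end{proof}

Each statement below holds with probability tending to one. We obtain it under $\Pb^+$ or its mirror image, and it passes to $\Pb^0$, which has a bounded density with respect to both.

The height at the tagged plus is given by the Poisson counts of Lemma~\ref{lem:burke}, and the letters to its left are independent. By Bernstein's inequality and a union bound,
\begin{equation}\label{eq:apriori}
\begin{aligned}
N(x,t)&=\Eb N(x,t)+O(t^{1/2}\log t),\\
H_k(x,t)-H_k(x',t)&=O(|x-x'|^{1/2}\log t),
\end{aligned}
\end{equation}
uniformly for $x,x'$ between the tagged particles. These particles move at speeds $-\alpha-\bar v<\lambda_2$ and $\beta-\bar v>\lambda_1$.

Let $y$ be the position of minus $J_1$, and let $n$ be the number of labelled pluses to its right. Then $N_-(y,t)=J_1-1$ and $N_+(y,t)=1-n$. By \eqref{eq:corners} and \eqref{eq:apriori},
\[
y=x_1+O(t^{1/2}\log t),\qquad n-I_1=L+o(L),\qquad N_0(y,t)<K_1 .
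\]
With the mirror statements, this shows that $\mathcal G$ holds. It also shows that $\xi^\sharp_{I_1}$ and $\eta^\sharp_{J_2}$ depend only on the region between the tagged particles and on the sweeps. By Proposition~\ref{prop:couple} we may thus evaluate \eqref{eq:exact} under $\Pb^0$, with an error $o(1)$.

The coordinate $\xi^\sharp_{I_1}$ is the value of $\xi_{I_1}$ in the reading procedure just before the site $y$ is read. In the relevant range every run without a plus has length at most $\log^2t$. So this value differs by $O(\log^2t)$ from the value when plus $n$ is read, and at that moment $\xi_n=N_0(y,t)+O(\log^2t)$. Apply Lemma~\ref{lem:gaps} and Bernstein's inequality, with a union bound over the $O(t)$ possible values of $n$. We get
\begin{align*}
\xi^\sharp_{I_1}-K_1&=N_0(y,t)-K_1+\frac{a}{\beta-a}(n-I_1)+O(L^{1/2}\log t)\\
&=a\big(H_1(y,t)-H_1(N^{(1)})\big)+O(t^{3/10}\log t)\\
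&=a\big(H_1(x_1,t)+s_1/\eps_1\big)+o(t^{1/3}).
\end{align*}
The last line uses \eqref{eq:apriori} and \eqref{eq:Hcorner}. By symmetry $\eta^\sharp_{J_2}+K_2=b\big(H_2(x_2,t)+s_2/\eps_2\big)+o(t^{1/3})$.

Propositions~\ref{prop:exact} and \ref{prop:limit} therefore give
\[
\Pb^0\big({-\eps_k}H_k(x_k,t)\le s_k+\delta_k,\ k=1,2\big)\to\mathsf F_{w_1}(s_1)\mathsf F_{w_2}(s_2),
\]
with errors $\delta_k$ that tend to zero in probability. This holds for all $s_1,s_2$ and the limit is continuous, so the errors can be dropped. Lemma~\ref{lem:palm} replaces $\Pb^0$ by $\Pb$. \qed

\section{The two-point function}\label{sec:two}
For the TASEP, convergence of the two-point function was deduced from tail estimates \cite{BFP}. The following argument needs only convergence in law.

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The telescoping in Lemma~\ref{lem:burke} shows that the time reversed stationary process exchanges $\sigma\tau\to\tau\sigma$ at rate $\max(v_\tau-v_\sigma,0)$. This is the spatial reflection of the original process, and hence $\Sigma_{12}=\Sigma_{21}$.

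By Cauchy--Schwarz, convolution with $\Sigma_{kl}(\cdot,t)$ is a contraction on $\ell^2(\mathbb Z)$, so its Fourier transform is bounded by $1$. The sums in the corollary are thus bounded by the $L^1$ norm of the Fourier transform of $\psi$, and hence by $\mathsf c\|\psi\|_{H^1}$, uniformly in $t$. By piecewise linear approximation it suffices to treat the tent functions $\psi(z)=\max(1-|z-w|/\delta,0)$. For the same reason we may ignore rounding.

Put $A_k(x,y)=\eps_k(H_k(x,t)-H_k(y,0))$. Take $x=\lambda_kt+w\ell_k$, $x'=x+\delta\ell_k$, $y=0$ and $y'=\delta\ell_k$. We have
\begin{multline}\label{eq:polar}
2\eps_k^2\big(H_k(x',t)-H_k(x,t)\big)\big(H_k(y',0)-H_k(y,0)\big)\\
=A_k(x,y')^2+A_k(x',y)^2-A_k(x,y)^2-A_k(x',y')^2 .
\end{multline}
Each factor on the left is a random walk increment over $O(t^{2/3})$ steps, so the left side is bounded in $L^2$. Since $\eps_k^2\chi_k\ell_k=2$, its expectation is $4\delta$ times the first sum in the corollary.

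By Theorem~\ref{thm:main} and translation invariance, the four variables on the right are jointly tight. Every subsequential limit has marginals $\mathsf F_{w-\delta},\mathsf F_{w+\delta},\mathsf F_w,\mathsf F_w$. Uniform integrability of the whole expression \eqref{eq:polar} shows that the first sum tends to
\[
\frac{\mathsf g(w-\delta)+\mathsf g(w+\delta)-2\mathsf g(w)}{4\delta}=\int f_{\rm KPZ}(z)\psi(z)\,dz .
\]

For $l\ne k$ and $x''=\lambda_lt$, apply the same argument to
\[
\big(A_k(x',y)-A_k(x,y)\big)A_l(x'',y)-\big(A_k(x',y')-A_k(x,y')\big)A_l(x'',y').
\]
This equals $\eps_k\eps_l\big(H_k(x',t)-H_k(x,t)\big)\big(H_l(y',0)-H_l(y,0)\big)$, so its expectation is a fixed non-zero multiple of the second sum. By Theorem~\ref{thm:main}, each of its four terms converges in law to a product of two independent centred variables. The limit of the expectation is therefore zero.
\end{proof}

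\appendix
\section{Connection with nonlinear fluctuating hydrodynamics}\label{app}
The mean currents are $j_\sigma=\rho_\sigma(v_\sigma-\bar v)$. For a perturbation of the densities with $\sum\delta\rho_\sigma=0$, the equation $U'(\theta_k)=0$ gives
\[
\sum_\sigma\frac{\delta j_\sigma}{\theta_k-v_\sigma}=\lambda_k\sum_\sigma\frac{\delta\rho_\sigma}{\theta_k-v_\sigma},\qquad\chi_k\,\delta\theta_k=\sum_\sigma\frac{\delta\rho_\sigma}{\theta_k-v_\sigma}.
\]
Thus the $\phi_k$ are the normal modes of the Euler equations, with speeds $\lambda_k$, and $\delta\theta_k=\chi_k^{-1/2}\delta\phi_k$. Expanding $U'$ at infinity gives $\bar v=\beta-\alpha-\theta_1-\theta_2$, so
\[
\lambda_1=2\theta_1+\theta_2+\alpha-\beta,\qquad\lambda_2=\theta_1+2\theta_2+\alpha-\beta .
\]
Each speed depends on both modes, so the modes interact at quadratic order. The self-coupling of \cite{FSS,Spohn} is $G^k_{kk}=\frac12\,\partial\lambda_k/\partial\phi_k=\chi_k^{-1/2}$. The predicted width of the $k$th correlation peak is $(2\sqrt2\,|G^k_{kk}|\,t)^{2/3}$, which equals $\ell_k$.

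\end{document}
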